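\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pd}{\partial}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\fd}{\mathfrak d}
\newcommand{\sA}{\mathsf A}
\newcommand{\sR}{\mathsf R}
\newcommand{\nm}[1]{\|#1\|}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Physical Vacuum Problems for the Full Compressible Euler Equations with Unbounded Entropy: Well-posedness and Generic Non-existence across the Schwarzschild Threshold}
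\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
At a smooth physical vacuum boundary of a non-isentropic gas, the density behaves like $\dist^a$ for some $a>-1$. The existing nonlinear theory without symmetry covers the single value $a=1/(\gamma-1)$, at which the entropy is bounded. We settle all other values, in every dimension $d\ge2$ and for every $\gamma>1$. If $a>1/(\gamma-1)$, the free boundary problem is locally well-posed in $C^\infty$, rapidly expanding data give global solutions, and the linearly expanding affine motions are nonlinearly stable. If $a<1/(\gamma-1)$, generic $C^\infty$ data have no solution with $W^{3,\infty}$ velocity on any time interval. Thus Schwarzschild's convective criterion at the vacuum boundary is the exact condition for well-posedness.
\end{abstract}

\tableofcontents

\section{Introduction}

An inviscid ideal gas occupying a bounded moving domain $\Omega_t\subset\R^d$, $d\ge2$, obeys
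\begin{equation}\label{euler}
D_t\rho+\rho\Div v=0,\qquad \rho D_tv+\nabla p=0,\qquad D_tS=0,\qquad p=\rho^\gamma e^S,
\end{equation}
where $D_t=\pd_t+v\cdot\nabla$ and $\gamma>1$. The boundary $\Gamma_t$ moves with the gas, and $p=0$ on it. It is a \emph{physical vacuum} if the sound speed satisfies $c_s^2=\gamma p/\rho\simeq\dist(x,\Gamma_t)$.

For variable entropy this condition does not determine the decay of the density. It allows
\[
\rho\simeq\dist{}^{a},\qquad p\simeq\dist{}^{a+1}\qquad\text{for every }a>-1 .
\]
Then $S=(1-a(\gamma-1))\log\dist+O(1)$, so the entropy is unbounded unless $a=1/(\gamma-1)$. The square of the buoyancy frequency is
\begin{equation}\label{BV}
\frac{\nabla p}{\rho}\cdot\Big(\frac{\nabla\rho}{\rho}-\frac{\nabla p}{\gamma p}\Big)=\big(a(\gamma-1)-1\big)\,\frac{\text{positive factor}}{\dist}+O(1).
\end{equation}
Schwarzschild's criterion for stability against convection asks that this quantity be non-negative. With bounded entropy, buoyancy is a lower order effect. For all other $a$ it enters the principal part. Such exponents are common in astrophysics: Eddington's standard stellar model has $a=3$ and $\gamma=5/3$.

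\subsection{Backgrounds and Related Works}

\subsubsection*{Bounded entropy}
The physical vacuum condition goes back to \textsc{T.-P. Liu} \cite{Liu}. For isentropic flows, local well-posedness is due to \textsc{Coutand and Shkoller} \cite{CS} and \textsc{Jang and Masmoudi} \cite{JM}, and at low regularity to \textsc{Ifrim and Tataru} \cite{IT}. Bounded variable entropy was treated in one dimension by \textsc{Geng, Li, Wang, and Xu} \cite{GLWX}. \textsc{S. Liu and Luo} \cite{LL} proved Hadamard well-posedness and a continuation criterion for it in all dimensions.

\textsc{Sideris} \cite{Si} constructed global affine motions for all $a>0$. Their stability was proved in \cite{HJ,SS} for isentropic gases, and by \textsc{Rickard, Had\v zi\'c, and Jang} \cite{RHJ} for $a=1/(\gamma-1)$. Isentropic global solutions with small density were obtained in \cite{PHJ}.

\subsubsection*{Unbounded entropy}
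The multi-dimensional theories above control the vorticity through its transport equation. When $a\neq1/(\gamma-1)$, the baroclinic source in that equation has an extra factor $\dist^{-1}$. \textsc{Rickard} \cite{Ri} studied $a=0$ and imposed spherical symmetry to avoid this loss of weight. We know of no nonlinear result on well-posedness or ill-posedness for $a\ne1/(\gamma-1)$ without symmetry.

\subsubsection*{Convection and ill-posedness}
In the linear theory of equilibria, Schwarzschild's criterion decides stability; see \textsc{Lebovitz} \cite{Le} and the recent work of \textsc{Lin, Wang, and Zhu} \cite{LWZ}. For liquids, well-posedness depends on the Taylor sign condition, as shown by \textsc{Ebin} \cite{Eb}; see \cite{GT} for a compressible two-fluid version. In our setting the pressure gradient has the stable orientation for every $a$, so the ill-posedness found below has a different cause.

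\subsection{Reformulation of the Problems}

Let $\Omega$ be a smooth bounded domain with connected boundary $\Gamma$. Fix $w\in C^\infty(\overline\Omega)$, positive in $\Omega$ and equal to $\dist(x,\Gamma)$ in a collar of $\Gamma$. In the collar we use coordinates $(y,z)$, with $y\in\Gamma$ and $z=w$. We consider
\begin{equation}\label{data}
\rho_0=w^{a}r,\qquad p_0=w^{a+1}\pi,\qquad a>-1,\qquad r,\pi\in C^\infty(\overline\Omega)\text{ positive on }\overline\Omega .
\end{equation}

These are \emph{all} the smooth physical vacuum states. Indeed, suppose that $p_0/(\rho_0w)$ is smooth and positive on $\overline\Omega$, that the acceleration $-\pd p_0/\rho_0$ is smooth on $\overline\Omega$, and that $p_0\to0$ on $\Gamma$. Then $z\pd_z\log p_0$ is smooth, so $\log p_0=(a(y)+1)\log z+\text{smooth}$. Since $z\pd_y\log p_0$ is smooth too, $a$ is constant. Finally $p_0\to0$ gives $a>-1$.

Let $\eta(t,x)$ be the flow map, $v=\eta_t$, and $J=\det\pd\eta$. The symbol $\pd$ denotes Lagrangian derivatives. The symbols $\nabla=(\pd\eta)^{-\top}\pd$, $\Div$, and $dX=J\,dx$ denote the Eulerian gradient, divergence, and volume element. The density and the pressure are
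\[
\rho=\rho_0/J,\qquad p=w^{a+1}P,\qquad P:=\pi J^{-\gamma},
\]
and \eqref{euler} becomes
\begin{equation}\label{lag}
\eta_{tt}+F(\eta)=0,\qquad F(\eta):=\rho^{-1}\nabla p=\rho_0^{-1}\pd_k\big(p_0\,\Sigma_{\cdot k}(\pd\eta)\big),
\end{equation}
where $\Sigma(B)=(\det B)^{1-\gamma}B^{-\top}$. The operator $F$ is of second order, with coefficients smooth on $\overline\Omega$. No boundary condition is imposed. A solution of \eqref{lag} gives a solution of the free boundary problem as long as $\eta(t)$ is injective. This holds for a short time if $\eta(0)$ is an embedding.

\begin{defi}
A \emph{smooth datum} is a quadruple $\fd=(\eta_0,v_0,r,\pi)$ of functions in $C^\infty(\overline\Omega)$ with $\det\pd\eta_0$, $r$, $\pi$ positive on $\overline\Omega$. A \emph{classical solution with bound $M$} on $[0,T]$ is a solution of \eqref{lag} with
\[
\nm{\eta}_{W^{1,\infty}(0,T;W^{3,\infty}(\Omega))}\le M,\qquad J\ge1/M .
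\]
\end{defi}

\subsection{Dimensional Analysis and Function Spaces}

Near the boundary, sound waves have frequencies of size $z^{1/2}\pd$. By \eqref{BV}, buoyancy has frequency $z^{-1/2}$. The baroclinic term couples $z^{1/2}\pd_z$ to $\pd_y$. This suggests giving order one to each of $z^{-1/2}$, $z^{1/2}\pd_z$, and $\pd_y$, which is the scale of spaces used in \cite{JM}.

Fix a finite atlas consisting of interior charts and of boundary charts $(y,z)$. Each boundary chart is the product of a chart of $\Gamma$ with an interval $[0,z_0)$. For a multi-index $\alpha$, let $k=k(\alpha)$ be the number of $z$-derivatives in $\pd^\alpha$, with $k=0$ in interior charts. Set
\[
\nm{u}_{m,s}^2:=\sum_{\rm charts}\ \sum_{|\alpha|\le m}\int w^{s+k}|\pd^\alpha u|^2dx,\qquad \nm{u}_m:=\nm{u}_{m,a}.
\]
The same notation is used for functions defined in one chart. Let $X^m$ be the closure of $C^\infty(\overline\Omega)$ under $\nm{\cdot}_m$. Fix cutoffs $\chi$ subordinate to the atlas with $\sum\chi^2=1$. Inserting $\chi^2$ in the integrals gives equivalent norms, because transitions between boundary charts act on $y$ only.

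\subsection{Main Results}

\begin{theorem}[Local Well-posedness]\label{thm1}
Let $a>1/(\gamma-1)$.
\begin{enumerate}
\item Every smooth datum has a solution $\eta\in C^\infty([0,T]\times\overline\Omega)$. The time $T>0$ depends only on bounds for finitely many derivatives of the datum and on lower bounds for $\det\pd\eta_0$, $r$, and $\pi$.
\item The solution is unique among classical solutions.
\item If $\fd$ has a smooth solution on $[0,T_1]$ and $\fd_n\to\fd$ in $C^\infty$, then for large $n$ the solutions with data $\fd_n$ exist on $[0,T_1]$, and they converge to it in $C^\infty$.
\end{enumerate}
\end{theorem}

The underlying estimate, Proposition \ref{apriori}, loses no derivatives.

\begin{theorem}[Generic Non-existence]\label{thm2}
Let $-1<a<1/(\gamma-1)$, and consider smooth data with $\eta_0=\mathrm{id}$.
\begin{enumerate}
\item Suppose that $\fd$ has a classical solution on $[0,T]$. There are data $\fd_n\to\fd$ in $C^\infty$, equal to $\fd$ outside small interior balls, with the following property. For every $T'\in(0,T]$ and every $M$, only finitely many $\fd_n$ have a classical solution with bound $M$ on $[0,T']$.
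\item The data $(v_0,r,\pi)$ that have a classical solution on some time interval form a meagre set in the $C^\infty$ topology. In particular, a dense set of smooth data have no classical solution for any positive time.
\end{enumerate}
\end{theorem}

\begin{remark}
When $a=1/(\gamma-1)$, both $S_0$ and $p_0^{(\gamma-1)/\gamma}$ are smooth. In that case \cite{LL} gives local well-posedness in weighted Sobolev spaces of every high order, with a continuation criterion independent of the order. Combining this with Theorems \ref{thm1} and \ref{thm2}:
\begin{center}
\emph{the smooth physical vacuum problem is locally well-posed if and only if $a(\gamma-1)\ge1$.}
\end{center}
The case $a=0$ of Theorem \ref{thm2} shows that the symmetry assumption in \cite{Ri} cannot be removed. We do not consider self-gravitation or rough data.
\end{remark}

Now let $\Omega$ be the unit ball and $\pd p_0=-\rho_0x$. An example is $\rho_0=(1-|x|^2)^a$ and $p_0=(1-|x|^2)^{a+1}/(2a+2)$. Then $\eta=\sA(t)x$ solves \eqref{lag} if and only if
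\[
\sA''=(\det\sA)^{1-\gamma}\sA^{-\top}.
\]
These are the affine motions of \cite{Si}. We call one \emph{linearly expanding} if $\det\sA\simeq(1+t)^d$. For $d=3$ and $\gamma\le5/3$ this is automatic \cite{Si,RHJ}.

\begin{theorem}[Global Solutions]\label{thm3}
Let $a>1/(\gamma-1)$.
\begin{enumerate}
\item For every smooth datum $(\mathrm{id},v_0,r,\pi)$ on any $\Omega$, there is $H_0$ such that for $H\ge H_0$ the datum $(\mathrm{id},v_0+Hx,r,\pi)$ has a global smooth solution. Each $\eta(t)$ is an embedding, and $\eta(t)/(1+Ht)$ converges in $C^\infty$ as $t\to\infty$.
\item Every linearly expanding affine motion is nonlinearly stable. If $\fd_n$ converges to its datum in $C^\infty$, then for large $n$ the solution $\eta_n$ is global, each $\eta_n(t)$ is an embedding, and for every $l$
\[
\sup_{t\ge0}\Big(\frac{\nm{\eta_n(t)-\sA(t)x}_{C^l}}{1+t}+\nm{v_n(t)-\sA'(t)x}_{C^l}\Big)\to0 .
\]
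\end{enumerate}
\end{theorem}

For $a<1/(\gamma-1)$, Theorem \ref{thm2} shows that every affine motion is instantaneously unstable.

\subsection{Outline of the Arguments}

In \S\ref{s2} we prove an energy inequality for the linearized equation. It holds for every $a$, even when the potential energy is unbounded below. In \S\ref{s3} it is applied to differences of solutions, which gives uniqueness.

The a priori estimates of \S\ref{s4} make no use of the vorticity. Their main point is that $k$ normal derivatives of the flow map satisfy the linearized equation with $a$ replaced by $a+k$. Hence Schwarzschild's inequality makes the energy coercive at every order. Solutions are constructed in \S\ref{s5}.

In \S\ref{s6} we show that, when the criterion fails, differences of nonlinear solutions preserve a cone in which they grow at an arbitrarily large rate. The global results are proved in \S\ref{s7}.

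Several tools are borrowed. The increase of the weight with each normal derivative is from \cite{JM}. The good unknown is Alinhac's \cite{Al}. Degenerate parabolic regularization was used for this problem in \cite{CS}. The destabilizing displacement is the classical one of the energy principle; compare \cite{Le}. The cone argument is a variant of logarithmic convexity \cite{AN}. The rescaling in \S\ref{s7} follows \cite{Se,HJ,SS}.

\section{Linearized Systems and State Spaces}\label{s2}

\subsection{Linear Estimates}

Let $a>-1$, and let $\eta$ be a classical solution with bound $M$. Implicit constants in this subsection depend on $M$, $r$, and $\pi$. By \eqref{lag}, $v_t\in L^\infty_tW^{1,\infty}$. Write
\[
\ip{\xi,\zeta}=\int\rho_0\,\xi\cdot\zeta\,dx,\qquad \nm\xi^2=\ip{\xi,\xi},\qquad \psi=\Div v .
\]
Let $L=F'(\eta)$. Since $p_0=0$ on $\Gamma$, integration by parts gives
\[
\ip{L\xi,\zeta}=Q(\xi,\zeta):=\int p\big[(\gamma-1)\Div\xi\Div\zeta+\nabla_i\xi^j\nabla_j\zeta^i\big]dX .
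\]
Let $\mathfrak q$ denote the integrand of $Q(\xi,\xi)$, and let $I=\nm\xi^2$. For a weight $\varpi$ that vanishes on $\Gamma$ together with its gradient, or for compactly supported $\xi$, two integrations by parts give
\begin{equation}\label{ibp}
\int\varpi\nabla_i\xi^j\nabla_j\xi^i\,dX=\int\big[\varpi(\Div\xi)^2+2(\xi\cdot\nabla\varpi)\Div\xi+\nabla^2\varpi(\xi,\xi)\big]dX .
\end{equation}
Take $\varpi=p=w^{a+1}P$ and complete the square. If $a>0$, or if $\xi$ has compact support, we obtain
\begin{equation}\label{sign}
Q(\xi,\xi)=\int\frac{(\gamma p\Div\xi+\xi\cdot\nabla p)^2}{\gamma p}dX+c_a\int w^{a-1}P(\xi\cdot\nabla w)^2dX+O(I),
\end{equation}
where $c_a=(a+1)(a(\gamma-1)-1)/\gamma$.

For a time-dependent field $\xi$, the good unknown is
\[
V:=\xi_t-\xi\cdot\nabla v .
\]
The commutator formula $\pd_t\nabla_i=\nabla_i\pd_t-\nabla_iv^l\nabla_l$ gives
\begin{equation}\label{grad}
\pd_t\nabla_i\xi^j=\nabla_iV^j+\big(\nabla_i\xi^l\nabla_lv^j-\nabla_iv^l\nabla_l\xi^j\big)+\xi\cdot\nabla\nabla_iv^j,
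\end{equation}
and in particular
\begin{equation}\label{div}
\pd_t\Div\xi=\Div V+\xi\cdot\nabla\psi .
\end{equation}

\begin{prop}\label{linear}
Let $\xi\in W^{1,\infty}(0,T;W^{3,\infty})$ satisfy $\nm{\xi_{tt}+L\xi}\lesssim\nm\xi$. Put $g=(1-\gamma)\psi+w$ and
\[
K=\nm V^2,\qquad \cE=K+Q(\xi,\xi)+\ip{V,g\xi}.
\]
Then, for some $C\ge1$ and almost every $t$,
\begin{equation}\label{three}
\begin{gathered}
|I'-2\ip{\xi,V}|\le CI,\qquad \ip{\xi,V}'\ge2K-\cE-C\sqrt{KI}-CI,\\
\cE'\le C(K+I).
\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
We have $\xi_t=V+O(|\xi|)$ and $V_t=-L\xi+f$, with $\nm f\lesssim\sqrt K+\sqrt I$. The first two inequalities follow. Since $g$ and $g_t$ are bounded, we also have
\begin{equation}\label{Kprime}
K'=-2Q(\xi,V)+O(K+I),\qquad \ip{V,g\xi}'=-Q(\xi,g\xi)+O(K+I).
\end{equation}

Put $D=\int wp(\Div\xi)^2dX$. We call a term \emph{small} if it is $O(\sqrt{DI}+I)$. Since $p\simeq w\rho$, the integral of $p\Div\xi$ against any function of size $O(|\xi|)$ is small. Also $|\nabla p|\lesssim\rho$.

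The bracket in \eqref{grad} is a matrix commutator with $\nabla\xi$, so its contraction with $\nabla_j\xi^i$ vanishes. Using $\pd_t(p\,dX)=(1-\gamma)\psi p\,dX$, we get
\begin{align*}
Q(\xi,\xi)'={}&2Q(\xi,V)+(1-\gamma)\int\psi\,\mathfrak q\,dX\\
&+2(\gamma-1)\int p\Div\xi\;\xi\cdot\nabla\psi\,dX+\int p\nabla_j(\xi^i\xi^l)\nabla_i\nabla_lv^j\,dX .
\end{align*}
The third term is small. The fourth is $O(I)$ after integration by parts.

Next, for any $\phi\in W^{2,\infty}$,
\[
Q(\xi,\phi\xi)-\int\phi\,\mathfrak q\,dX=\int p\big[(\gamma-1)\Div\xi\;\xi\cdot\nabla\phi+(\xi\cdot\nabla\xi)\cdot\nabla\phi\big]dX .
\]
This is small, because the last term integrates to $-\int[\Div(p\xi)\,\xi\cdot\nabla\phi+p\nabla^2\phi(\xi,\xi)]dX$.

Finally, apply \eqref{ibp} with $\varpi=wp$, for which $|\nabla\varpi|\lesssim p$ and $|\nabla^2\varpi|\lesssim\rho$. It gives $\int w\,\mathfrak q\,dX=\gamma D+\text{small}$. Therefore
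\[
Q(\xi,\xi)'-2Q(\xi,V)-Q(\xi,g\xi)=-\gamma D+O(\sqrt{DI}+I)\le CI .
\]
Adding \eqref{Kprime} proves the last inequality.
\end{proof}

\subsection{Function Spaces}

In this subsection $a>0$ and $s\in\{a,a+1,a+2\}$. Hardy's inequality
\[
\int_0^{z_0}z^\sigma u^2dz\lesssim\int_0^{z_0}z^{\sigma+2}(u^2+u_z^2)dz,\qquad\sigma>-1,
\]
and the definitions give
\begin{equation}\label{hardy}
\nm u_{m-1,s}\lesssim\nm u_{m,s+1},\qquad \nm{\pd_yu}_{m-1,s}+\nm{\pd u}_{m-1,s+1}+\nm{\pd u}_{m-2,s}\lesssim\nm u_{m,s}.
\end{equation}

\begin{lemma}\label{sob}
With $s_0=\lceil a\rceil+d+2$, we have $\sup w^{k/2}|\pd^\alpha u|\lesssim\nm u_{|\alpha|+s_0}$.
\end{lemma}

\begin{proof}
Only boundary charts need an argument. For $f=\pd^\alpha u$ and $k\ge1$, we have $\sup_z z^kf^2\lesssim\int(z^{k-1}f^2+z^{k+1}f_z^2)dz$. For $k=0$ the same holds with both weights equal to $1$. Each use of Hardy's inequality raises the power of $z$ by two, while the norm requires an increase of one. After $\lceil a\rceil+1$ uses, all powers are at least those in the norm. Conclude with Sobolev's inequality in $y$.
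\end{proof}

Set $m_0=2s_0+14$ and $[u]_m=\sum_{|\alpha|\le m/2}\sup w^{k/2}|\pd^\alpha u|$. By \eqref{hardy} and Lemma \ref{sob}, $\bigcap_mX^m=C^\infty(\overline\Omega)$, and
\begin{equation}\label{low}
\sum_{i\le3}[\pd^iu]_m\lesssim\nm u_{m-1}\qquad(m\ge m_0).
\end{equation}

\begin{lemma}\label{chain}
Let $\Phi(x,f)$ be smooth near the range of the vector function $f$. For $1\le|\alpha|\le l\le m$,
\[
\nm{\pd^\alpha\Phi(x,f)-\Phi_f(x,f)\pd^\alpha f}_{L^2(w^{s+k})}\le C([f]_m)(1+\nm f_{l-1,s}).
\]
In particular, $\nm{\Phi(x,f)}_{l,s}\le C([f]_m)(1+\nm f_{l,s})$.
\end{lemma}

\begin{proof}
The difference is a sum of bounded multiples of products $\prod_i\pd^{\alpha_i}f$, with $\sum\alpha_i\le\alpha$ and $|\alpha_i|\le l-1$. Give the $i$th factor the weight $w^{k(\alpha_i)/2}$. All factors except the one of highest order are then bounded by $[f]_m$. The highest factor is bounded in $L^2(w^s)$.
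\end{proof}

We also need a Laplacian adapted to this scale. Choose a smooth positive measure $d\mu$ on $\overline\Omega$, equal to $dy\,dz$ in the collar. Choose a smooth quadratic form $\mathfrak g(\pd u)$, positive definite in $\Omega$ and equal to $z|\pd_zu|^2+|\nabla_\Gamma u|^2$ in the collar. Let $\Lambda\ge0$ be the self-adjoint operator on $L^2(w^ad\mu)$ defined by $\int w^a\mathfrak g(\pd u)\,d\mu$ on $X^1$. In the collar,
\[
\Lambda=-z\pd_z^2-(a+1)\pd_z-\Delta_\Gamma .
\]

\begin{lemma}\label{Lam}
For all $m\ge0$, $X^m$ is the domain of $\Lambda^{m/2}$, with equivalent norms.
\end{lemma}

\begin{proof}
First consider the model $\Gamma\times(0,\infty)$. Let $\phi_a(z)=z^{-a/2}J_a(2\sqrt z)$, where $J_a$ is the Bessel function. Then $z\phi_a''+(a+1)\phi_a'=-\phi_a$ and $\phi_a'=-\phi_{a+1}$. The Hankel transform
\[
\mathcal H_au(\omega)=\int_0^\infty u(z)\phi_a(\omega z)z^adz
\]
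is a unitary involution of $L^2(z^adz)$. It preserves the Schwartz class of $[0,\infty)$, and it turns $-z\pd_z^2-(a+1)\pd_z$ into multiplication by $\omega$. Moreover $\pd_z^ku=(-1)^k\mathcal H_{a+k}\mathcal H_au$. Hence
\[
\int z^{a+k}|\pd_z^ku|^2dz=\int\omega^{a+k}|\mathcal H_au|^2d\omega .
\]
Expanding in eigenfunctions of $\Delta_\Gamma$ proves the lemma for the model.

On $\Omega$, the cases $m=0,1$ hold by definition, and $\Lambda$ maps $X^{m+2}$ to $X^m$. Conversely, let $u\in X^{m+1}$ and $\Lambda u\in X^m$. For a collar cutoff $\vartheta(z)$ equal to $1$ near $\Gamma$, we have $\Lambda(\vartheta u)\in X^m$. The model case gives $\vartheta u\in X^{m+2}$. Interior elliptic regularity handles $(1-\vartheta)u$. The lemma follows by induction.
\end{proof}

\section{Uniqueness of Classical Solutions}\label{s3}

\begin{lemma}\label{diff}
Let $a>-1$. Let $\eta$ and $\tilde\eta$ be classical solutions with bound $M$ and the same $r,\pi$. Then $\xi=\tilde\eta-\eta$ satisfies $\nm{\xi_{tt}+L\xi}\lesssim_M\nm\xi$. In particular, \eqref{three} holds.
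\end{lemma}

\begin{proof}
The operator $F$ is affine in $\pd^2\eta$, with coefficients smooth in $(x,\pd\eta)$. After cutting off $\Sigma$ outside a compact set of invertible matrices, Taylor's formula gives
\[
|\xi_{tt}+L\xi|\lesssim|\pd\xi|^2+|\pd\xi||\pd^2\xi| .
\]
For $x\in\Omega$ and small $s>0$, the set $\Omega\cap B(x,s)$ has $\rho_0\,dx$-measure $\simeq s^d(w(x)+s)^a$. It contains a ball $B'$ of radius $\simeq s$ on which $w\simeq w(x)+s$. Thus $\rho_0\,dx$ is doubling, and its maximal operator $\cM$ is bounded on $L^2(\rho_0)$.

On $B'$, compare $\xi$ with its quadratic Taylor polynomial at $x$. The equivalence of norms on polynomials gives
\[
s|\pd\xi(x)|+s^2|\pd^2\xi(x)|\lesssim\cM\xi(x)+s^3 .
\]
Since $\cM\xi\lesssim1$, we may take $s\simeq(\cM\xi(x))^{1/3}$. Then $|\pd\xi|\lesssim(\cM\xi)^{2/3}$ and $|\pd^2\xi|\lesssim(\cM\xi)^{1/3}$. Hence $|\xi_{tt}+L\xi|\lesssim\cM\xi$.
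\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}(2)]
If $a(\gamma-1)\ge1$, then \eqref{sign} gives $\cE+C_1I\gtrsim K+I$ for a large constant $C_1$. By \eqref{three}, $(\cE+C_1I)'\lesssim\cE+C_1I$. Gr\"onwall's inequality shows that $\xi=0$ when the data agree.
\end{proof}

\section{A Priori Estimates}\label{s4}

Throughout \S\S\ref{s4}--\ref{s5}, $a(\gamma-1)>1$. We study the more general system
\begin{equation}\label{gen}
\eta_t=v,\qquad v_t+\nu(t)v+\lambda(t)F(\eta)+\varepsilon\Lambda v=0,\qquad0\le\varepsilon\le1 .
\end{equation}
Here $\nu$ and $\lambda$ are smooth on an interval $[0,T_*)$, and
\begin{equation}\label{nulam}
\nu\ge0,\qquad0<\lambda\le1,\qquad\lambda'\le0 .
\end{equation}
The Euler equations correspond to $\nu=\varepsilon=0$ and $\lambda=1$. The viscosity is used in \S\ref{s5}, and the coefficients $\nu,\lambda$ are used in \S\ref{s7}.

Fix $m\ge m_0$ and a smooth solution with
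\begin{equation}\label{M}
\nm\eta_{m-1}+\nm v_{m-1}+\nm{1/J}_{L^\infty}\le M .
\end{equation}
Implicit constants depend on $m$, $M$, and finitely many derivatives of $r^{\pm1}$ and $\pi^{\pm1}$. They do not depend on $\varepsilon$, $\nu$, or $\lambda$. By \eqref{low}, all the norms $[\,\cdot\,]_m$ needed in Lemma \ref{chain} are bounded. The functions $P$, $\nabla v$, $F$, and $\Lambda v$ are bounded in $W^{1,\infty}$.

\subsection{Good Unknowns and Energies}

Work in one positively oriented chart. Let $j$ and $\cC$ be the determinant and the cofactor matrix of $\pd\eta$ in the chart coordinates. Then $\cC\pd=j\nabla$, and $\varrho:=rj/J$ is smooth, positive, and independent of time. Put
\[
G:=w^{-a}\nabla p=(a+1)P\nabla w+w\nabla P,\qquad n:=\cC\pd w=j\nabla w .
\]
The field $G$ is bounded in $W^{1,\infty}$, and
\begin{equation}\label{Fchart}
F=\varrho^{-1}jG=(a+1)\varrho^{-1}Pn+wY,\qquad Y:=\varrho^{-1}\cC\pd P .
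\end{equation}
In a boundary chart, $n$ is a column of $\cC$ that depends on $\pd_y\eta$ only.

For $1\le|\alpha|\le m$, let $b=a+k$ and define
\[
\xi=\pd^\alpha\eta,\qquad V=\pd^\alpha v-\xi\cdot\nabla v,\qquad \theta=\Div\xi,\qquad\Theta=-\frac{\pd^\alpha P}{\gamma P},\qquad h=\xi\cdot G .
\]
The norm to be propagated is
\[
\cN_m^2:=1+\nm\eta_m^2+\nm v_m^2+\lambda\nm P_{m,a+1}^2+\lambda\sum\int\chi^2w^{b-1}h^2dx+\varepsilon\nm\eta_{m+1}^2 .
\]
Here and below, $\sum$ runs over the charts and over $1\le|\alpha|\le m$.

\begin{prop}\label{apriori}
If \eqref{M} holds on $[0,t]$, then
\begin{equation}\label{est1}
\cN_m(t)^2+\varepsilon\int_0^t\nm v_{m+1}^2\le Ce^{Ct}\cN_m(0)^2 .
\end{equation}
Moreover,
\begin{equation}\label{est2}
\frac d{dt}\nm v_{m-1}\le C(\cN_m+\varepsilon\nm v_{m+1}).
\end{equation}
\end{prop}

\subsection{Admissible Errors}

Let $\cA=1+\nm\eta_m+\nm P_{m,a+1}$, so that $\sqrt\lambda\,\cA\lesssim\cN_m$. We write $u\approx u'$ if $\nm{u-u'}_{L^2(w^b)}\lesssim\cA$ in the chart.

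\begin{lemma}\label{errors}
\begin{enumerate}
\item The difference $R=\Theta-\theta$ satisfies
\[
\nm R_{L^2(w^{b+1})}\lesssim1+\nm\eta_m,\qquad\nm{R_t}_{L^2(w^{b+1})}\lesssim1+\nm\eta_m+\nm v_m .
\]
\item $\nm F_{m-1}\lesssim\cA\lesssim1+\nm\eta_{m+1}$.
\item $\varrho\,\pd^\alpha F\approx j\big[-\gamma w^{-b}\nabla(w^{b+1}P\Theta)+\theta G-\nabla h\big]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $P=\Phi(x,\pd\eta)$. Its linearization in the direction $\xi$ is $-\gamma P\theta$. So $-\gamma PR$ is the remainder in Lemma \ref{chain} for $f=\pd\eta$. Its time derivative is the remainder for the function $\Phi_f(x,f)\dot f$ of the pair $(f,\dot f)=(\pd\eta,\pd v)$. Apply that lemma with $s=a+1$, and use \eqref{hardy}.

(2) Consider a boundary chart. By \eqref{hardy},
\begin{equation}\label{list}
\begin{split}
&\nm{(\pd_y\eta,P)}_{m-1,a}+\nm{(\pd\eta,\pd_yP)}_{m-1,a+1}\\
&\qquad+\nm{(\pd\eta,\pd P)}_{m-1,a+2}+\nm{(\pd\eta,\pd P)}_{m-2,a+1}\lesssim\cA .
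\end{split}
\end{equation}
Also $\nm{wY}_{m-1}\lesssim\nm Y_{m-1,a+2}+\nm Y_{m-2,a+1}$. Thus \eqref{Fchart} and Lemma \ref{chain} give $\nm F_{m-1}\lesssim\cA$. The same lemma gives $\nm P_{m,a+1}\lesssim1+\nm{\pd\eta}_{m,a+1}\lesssim1+\nm\eta_{m+1}$.

(3) Let $\dot\cC$ be the linearization of $\cC$ in the direction $\xi$. For any function $f$,
\[
\dot\cC\pd f=j\big(\theta\nabla f-(\nabla\xi)^\top\nabla f\big),\qquad\text{where }((\nabla\xi)^\top u)_i=u_l\nabla_i\xi^l .
\]
In a boundary chart, $\pd^\alpha(wY)=w\pd^\alpha Y+k\,\pd^{\alpha'}Y$, where $\pd^\alpha=\pd_z\pd^{\alpha'}$ if $k\ge1$. We use Lemma \ref{chain} and \eqref{list} three times.

With $f=(\pd_y\eta,P)$, $s=a$, and $l=m$,
\[
\varrho\,\pd^\alpha(\varrho^{-1}Pn)\approx n\,\pd^\alpha P+P\dot\cC\pd w .
\]
With $f=(\pd\eta,\pd P)$, $s=a+2$, and $l=m$,
\[
\varrho w\,\pd^\alpha Y\approx w\,\cC\pd\pd^\alpha P+w\,\dot\cC\pd P .
\]
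With $f=(\pd\eta,\pd P)$, $s=a+1$, and $l=m-1$, the remainder for $\pd^{\alpha'}Y$ lies in $L^2(w^b)$, since $\alpha'$ has $k-1$ normal derivatives. The terms linear in $\pd^{\alpha'}\pd\eta$ or $\pd^{\alpha'}\pd_yP$ are $\approx0$, by the second norm in \eqref{list}. Only the term with $\pd^{\alpha'}\pd_zP$ is left:
\[
\varrho\,\pd^{\alpha'}Y\approx n\,\pd^\alpha P .
\]
If $\alpha'=0$, this relation is trivial, as both sides are bounded.

Since $a+1+k=b+1$, the three relations add up to
\[
\varrho\,\pd^\alpha F\approx(b+1)n\,\pd^\alpha P+w\,\cC\pd\pd^\alpha P+j\big(\theta G-(\nabla\xi)^\top G\big).
\]
The first two terms equal $jw^{-b}\nabla(w^{b+1}\pd^\alpha P)$. Also $(\nabla\xi)^\top G=\nabla h+O(|\xi|)$. This proves (3) in boundary charts.

In interior charts all the norms are ordinary Sobolev norms. The same computations apply with $k=0$, and the terms where a derivative falls on $w$ are $\approx0$.
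\end{proof}

\subsection{Coercivity Estimates}

Define
\[
K_\alpha=\frac12\int\chi^2w^b\varrho|V|^2dx,\qquad
\Pi_\alpha=\frac12\int\chi^2jw^{b-1}\Big[\gamma P(w\Theta)^2+2(w\theta)h+\frac{b\,h^2}{(a+1)P}\Big]dx .
\]
If $\theta$ is replaced by $\Theta$, the bracket is a quadratic form in $(w\Theta,h)$ with determinant
\[
\frac{\gamma b}{a+1}-1\ \ge\ \frac{a(\gamma-1)-1}{a+1}\ >\ 0 .
\]
This is where Schwarzschild's inequality is used. By Lemma \ref{errors}(1), the replacement costs at most a small multiple of $\int\chi^2w^{b-1}h^2$ plus $C(1+\nm\eta_m^2)$. Hence, for a large constant $B$,
\[
\Pi:=\sum\Pi_\alpha+B(1+\nm\eta_m^2)\simeq\cA^2+\sum\int\chi^2w^{b-1}h^2dx .
\]
Since $V=\pd^\alpha v+O(|\xi|)$, it follows that
\begin{equation}\label{coer}
E:=\nm v_0^2+\sum K_\alpha+\lambda\Pi+B(1+\nm\eta_m^2)+\varepsilon\nm\eta_{m+1}^2\simeq\cN_m^2 .
\end{equation}

\subsection{Propagation Estimates}

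\begin{proof}[Proof of Proposition \ref{apriori}]
\emph{Step 1: Evolution equations.} The commutator formula and $p_t=-\gamma p\psi$ give
\[
G_t=-(\nabla v)^\top G-\gamma\psi G-\gamma wP\nabla\psi .
\]
In $h_t$, the term $-\xi\cdot(\nabla v)^\top G$ cancels against $(\xi\cdot\nabla v)\cdot G$. This matters, because neither term is controlled in $L^2(w^{b-1})$. Together with \eqref{div}, we get
\begin{equation}\label{kin}
h_t=V\cdot G+O(|h|+w|\xi|),\qquad\theta_t=\Div V+O(|\xi|),\qquad\Theta_t=\theta_t+R_t .
\end{equation}
By \eqref{gen} and the $W^{1,\infty}$ bounds on $F$ and $\Lambda v$,
\begin{equation}\label{Vt}
V_t=-\nu V-\lambda\pd^\alpha F-\varepsilon\pd^\alpha\Lambda v+O(|\pd^\alpha v|+|\xi|).
\end{equation}
The error does not involve $\nu$, because the two friction terms combine into $-\nu V$.

\emph{Step 2: The pressure term.} Insert Lemma \ref{errors}(3) and integrate by parts. There are no boundary terms, since $b>0$. Terms with a derivative on $\chi$ are bounded by $\cA\nm V_{L^2(w^b)}$. Thus
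\begin{equation}\label{press}
\begin{split}
-\lambda\int\chi^2w^b\varrho\,\pd^\alpha F\cdot V\,dx=-\lambda\int\chi^2j\Big[&\gamma w^{b+1}P\Theta\Div V+w^b\theta\,G\cdot V\\
&+w^bh\Div V+b\,w^{b-1}h\,\nabla w\cdot V\Big]dx+O(\cN_m^2).
\end{split}
\end{equation}
On the other hand, $j_t$ and $P_t$ are bounded, so
\[
\lambda\Pi_\alpha'=\lambda\int\chi^2j\Big[\gamma w^{b+1}P\Theta\Theta_t+w^b\theta h_t+w^bh\theta_t+\frac{b\,w^{b-1}hh_t}{(a+1)P}\Big]dx+O(\cN_m^2).
\]
Substitute \eqref{kin}, and use $V\cdot G=(a+1)P\,\nabla w\cdot V+O(w|V|)$ in the last term. The main terms are exactly those in \eqref{press}, with the opposite sign. Each error is bounded by $\lambda$ times a product of two of the quantities
\[
\nm{(\Theta,\theta,R_t)}_{L^2(w^{b+1})},\qquad\nm{\chi h}_{L^2(w^{b-1})},\qquad\nm{(\xi,V)}_{L^2(w^b)} .
\]
Each of these is $O(\lambda^{-1/2}\cN_m)$. Hence the left side of \eqref{press} equals $-\lambda\Pi_\alpha'+O(\cN_m^2)$.

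\emph{Step 3: The viscous term.} In a boundary chart,
\[
\pd^\alpha\Lambda v=-z^{-b}\pd_z(z^{b+1}\pd_z\pd^\alpha v)-\Delta_\Gamma\pd^\alpha v-[\pd^\alpha,\Delta_\Gamma]v .
\]
The commutator has order at most $m+1$, with at most $k$ normal derivatives. So it is bounded in $L^2(w^b)$ by $\nm v_{m+1}$. In interior charts $\Lambda$ is uniformly elliptic. Integrating by parts, and using $V=\pd^\alpha v-\xi\cdot\nabla v$, we get
\[
\sum\int\chi^2w^b\varrho\,\pd^\alpha\Lambda v\cdot V\,dx\ge c\nm v_{m+1}^2-C\nm v_{m+1}(\nm v_m+\nm\eta_{m+1}).
\]

\emph{Step 4: Conclusion.} The contributions of $-\nu V$, $-\nu v$, and $\lambda'\Pi$ to $E'$ are non-positive. The derivative of $\varepsilon\nm\eta_{m+1}^2$ is at most $2\varepsilon\nm\eta_{m+1}\nm v_{m+1}$. The remaining lower order terms in $E$ contribute $O(\cN_m^2)$. Young's inequality gives
\[
E'+\tfrac c2\,\varepsilon\nm v_{m+1}^2\lesssim\cN_m^2 .
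\]
Now \eqref{est1} follows from \eqref{coer}. For \eqref{est2}, take the $X^{m-1}$ inner product of \eqref{gen} with $v$, and use Lemma \ref{errors}(2) and $\nu\ge0$.
\end{proof}

\section{Existence of Smooth Solutions}\label{s5}

\begin{prop}\label{exist}
For every smooth datum there is $T>0$ such that \eqref{gen} with $\varepsilon=0$ has a smooth solution on $[0,\min(T,T_*))$. The time $T$ depends on the datum as in Theorem \ref{thm1}(1). Each norm $\nm{(\eta,v,1/J)}_{C^l(\overline\Omega)}$ is bounded on this interval in terms of finitely many derivatives of the datum and the lower bounds. Neither $T$ nor these bounds depend on $\nu,\lambda$ satisfying \eqref{nulam}.
\end{prop}

\begin{proof}
\emph{Step 1: Fixed $\varepsilon>0$.} Let $m\ge m_0$. By Lemma \ref{Lam} and the spectral theorem, the equation $u_t+\varepsilon\Lambda u=f$ has a unique solution with
\begin{equation}\label{maxreg}
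\nm u_{C_tX^m\cap L^2_tX^{m+1}}\le C_\varepsilon\big(\nm{u(0)}_m+\nm f_{L^2_tX^{m-1}}\big)
\end{equation}
on bounded time intervals. By Lemma \ref{errors}(2), $F$ maps bounded subsets of $X^{m+1}$ on which $J\ge c>0$ to bounded subsets of $X^{m-1}$. The same product estimates, applied to $F'(\eta)\xi$, show that this map is locally Lipschitz.

If $v\in L^2_tX^{m+1}$, then $\eta=\eta_0+\int_0^tv\in C_tX^{m+1}$. The source $-\nu v-\lambda F(\eta)$ then lies in $L^\infty_tX^{m-1}$, and gains a factor $\sqrt t$ in \eqref{maxreg}. The contraction principle gives a unique local solution in $X^{m+1}\times X^m$. It continues while this norm and $1/J$ stay bounded.

In the bound $\nm F_m\le C(1+\nm\eta_{m+2})$, the constant depends only on $\nm\eta_m$ and $\nm{1/J}_{L^\infty}$. So \eqref{maxreg} and Gr\"onwall's inequality show that the solution at level $m+1$ lives as long as the one at level $m$. The solution is therefore smooth. It continues while $\nm\eta_{m_0+1}+\nm v_{m_0}+\nm{1/J}_{L^\infty}$ is bounded.

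\emph{Step 2: Uniform bounds.} Since $b>0$, $\cN_m(0)$ is bounded in terms of finitely many derivatives of the datum. Take $m=m_0$. Let $M$ be the initial value of the left side of \eqref{M}, plus one. While \eqref{M} holds, Proposition \ref{apriori} and $|\pd_tJ^{-1}|\le C$ show that this left side increases by at most
\[
C(t+\sqrt t)\,e^{Ct}\cN_{m_0}(0).
\]
So \eqref{M} holds up to a time $T$ independent of $\varepsilon$, $\nu$, and $\lambda$. By \eqref{est1} and Step 1, the solution exists on $[0,\min(T,T_*))$. A bound on $\cN_m$ gives \eqref{M} at level $m+1$. By induction, every $\cN_m$ is bounded uniformly.

\emph{Step 3: The limit.} The equation bounds the time derivatives on compact subintervals. By the Arzel\`a--Ascoli theorem, a subsequence converges as $\varepsilon\to0$ to a smooth solution with the same bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}(1) and (3)]
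Part (1) is the case $\nu=0$, $\lambda=1$. For (3), let $T$ be a lifespan valid for all data near the compact set $\{(\eta(t),v(t),r,\pi):0\le t\le T_1\}$. On $[0,T/2]$ the solutions $\eta_n$ are bounded in every $C^l$. Every subsequential limit equals $\eta$, by uniqueness. So $\eta_n\to\eta$ in $C^\infty$ on this interval. Repeating the argument finitely many times covers $[0,T_1]$.
\end{proof}

\section{Generic Non-existence}\label{s6}

\subsection{An Invariant Cone}

\begin{lemma}\label{cone}
Suppose that \eqref{three} holds on $[0,T]$, and let $\kappa=6C^2$. Let $\tau_0$ satisfy $\tau_0e^{-\kappa T}\ge7C^2$. If $\ip{\xi,V}>\tau_0I$ and $\cE\le0$ at $t=0$, then
\[
I(T)\ge I(0)\exp\big(\tau_0e^{-\kappa T}T\big).
\]
\end{lemma}

\begin{proof}
Put $\tau=\tau_0e^{-\kappa t}$ and
\[
U=\ip{\xi,V}-\tau I,\qquad W=\nm{V-\tau\xi}^2,\qquad Z=CU+2C\tau I-\cE .
\]
Then $K=W+2\tau U+\tau^2I$. Since $\sqrt K\le\sqrt W+\tau\sqrt I$, we have $C\sqrt{KI}+CI\le W+3C^2\tau I$. By \eqref{three} and $\tau\ge\kappa+C$,
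\begin{align*}
U'&\ge W+2\tau U-\cE+(\kappa-4C^2)\tau I\ \ge\ W+(2\tau-C)U+Z,\\
(\tau I)'&\ge2\tau U+\tau^2I,\\
\cE'&\le C(W+2\tau U+2\tau^2I).
\end{align*}
Combining these three inequalities gives
\[
Z'\ge CZ+(4C\tau-C^2)U .
\]
Initially $U>0$ and $Z\ge0$. As long as $U>0$, the last inequality keeps $Z\ge0$, and then $U'\ge0$. Hence $U>0$ on $[0,T]$. Finally, $I'\ge2U+(2\tau-C)I\ge\tau I$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

\emph{Step 1: The displacement.} Fix $x_*\in\Gamma$, with inner unit normal $\mathbf e$. Since $d\ge2$, there is a divergence-free field $u\in C_c^\infty(B(0,1))$ with $u\cdot\mathbf e\not\equiv0$. For small $\ell>0$, put
\[
\varphi(x)=p_0(x)^{-1/\gamma}\,u\Big(\frac{x-x_*-2\ell\mathbf e}{\ell}\Big).
\]
Then $\Div(p_0^{1/\gamma}\varphi)=0$, so the first integral in \eqref{sign} vanishes at $t=0$. On the support of $\varphi$ we have $w\simeq\ell$ and $\pd w=\mathbf e+O(\ell)$. Since $c_a<0$, there is $c>0$ such that, for small $\ell$,
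\begin{equation}\label{neg}
Q(\varphi,\varphi)\big|_{t=0}\le-5\tau_0^2\nm\varphi^2,\qquad\tau_0:=c\,\ell^{-1/2}.
\end{equation}

\emph{Step 2: The perturbed data.} Let $\delta=\exp(-\ell^{-1/4})$ and $\Psi=\mathrm{id}+\delta\varphi$. Define $\fd_\ell$ by
\[
\rho_\ell\circ\Psi=\frac{\rho_0}{\det\pd\Psi},\qquad p_\ell\circ\Psi=\frac{p_0}{(\det\pd\Psi)^\gamma},\qquad v_\ell\circ\Psi=v_0+\delta(2\tau_0\varphi+\varphi\cdot\pd v_0).
\]
These data agree with $\fd$ outside the ball $B(x_*+2\ell\mathbf e,\ell)$. They converge to $\fd$ in $C^\infty$, because $\delta$ decays faster than every power of $\ell$.

\emph{Step 3: Growth.} Suppose that, along a sequence $\ell\to0$, the datum $\fd_\ell$ has a classical solution $\eta_\ell$ with bound $M$ on $[0,T']$. Then $\tilde\eta=\eta_\ell\circ\Psi$ solves \eqref{lag} with the original $r,\pi$, and with a bound independent of $\ell$. By Lemma \ref{diff}, $\xi=\tilde\eta-\eta$ satisfies \eqref{three} with $C$ independent of $\ell$.

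At $t=0$ we have $\xi=\delta\varphi$ and $V=2\tau_0\xi$. So $\ip{\xi,V}=2\tau_0I$. By \eqref{neg},
\[
\cE(0)\le\big(-\tau_0^2+2\tau_0\nm{g(0)}_{L^\infty}\big)I(0)\le0
\]
for small $\ell$. Lemma \ref{cone} gives, for some $c'>0$ independent of $\ell$,
\[
I(T')\ge\nm\varphi^2\exp\big(c'\ell^{-1/2}-2\ell^{-1/4}\big).
\]
The right side tends to infinity, since $\nm\varphi$ is comparable to a power of $\ell$. But $I(T')$ is bounded uniformly. This contradiction proves (1).

\emph{Step 4: Category.} The smooth triples $(v_0,r,\pi)$ with $r,\pi>0$ form an open subset of a Fr\'echet space, hence a Baire space. For $M\in\mathbb N$, let $\mathcal S_M$ be the set of those that have a classical solution with bound $M$ on $[0,1/M]$.

The set $\mathcal S_M$ is closed. Indeed, along a convergent sequence of data in $\mathcal S_M$, a subsequence of the solutions converges in $C_tC^2_x$. The limit solves \eqref{lag} with the limiting datum, and the bounds pass to the weak-$*$ limit. By (1), $\mathcal S_M$ has empty interior. Every datum with a classical solution belongs to some $\mathcal S_M$. This proves (2). \qed

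\section{Global Solutions}\label{s7}

\subsection{Rescaling}

Let $\omega=d(\gamma-1)$, $\sigma=\min(1,\omega/2)$, and $\sR=1+Ht$ with $H>0$. Put
\[
\eta=\sR\,\zeta,\qquad \frac{ds}{dt}=\sR^{-1-\sigma},\qquad s(0)=0 .
\]
The half-line $t\ge0$ corresponds to $0\le s<s_*:=1/(\sigma H)$. Since $F(\sR\zeta)=\sR^{-1-\omega}F(\zeta)$, equation \eqref{lag} becomes
\begin{equation}\label{resc}
\zeta_{ss}+(1-\sigma)H\sR^\sigma\zeta_s+\sR^{2\sigma-\omega}F(\zeta)=0,\qquad v=H\zeta+\sR^{-\sigma}\zeta_s .
\end{equation}
This is \eqref{gen} with $\varepsilon=0$, and its coefficients satisfy \eqref{nulam}.

\subsection{Proof of Theorem \ref{thm3}}

(1) The data for \eqref{resc} are $\zeta(0)=\mathrm{id}$ and $\zeta_s(0)=v_0$, which do not depend on $H$. For large $H$, $s_*$ is smaller than the time $T$ of Proposition \ref{exist}. So $\zeta$ exists on $[0,s_*)$, and $\zeta_s$ is bounded in every $C^l$, uniformly in $H$. Hence $\zeta$ converges in $C^\infty$ as $s\to s_*$. It stays within $O(1/H)$ of the identity in $C^1$, so it is an embedding for large $H$.

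(2) Take $H=1$. The quantity $\frac12|\sA'|^2+(\det\sA)^{1-\gamma}/(\gamma-1)$ is conserved, so $|\sA|\lesssim\sR$. As $\det\sA\simeq\sR^d$, we get $|\sA^{-1}|\lesssim\sR^{-1}$. Therefore
\[
|(\sR\sA'-\sA)'|=\sR|\sA''|\lesssim\sR^{-\omega}.
\]
For the affine motion, $\zeta=\sA x/\sR$ is bounded and uniformly invertible. Also
\[
|\zeta_s|=\sR^{\sigma-1}|(\sR\sA'-\sA)x|\lesssim\sR^{\sigma-1}\Big(1+\int_0^t\sR^{-\omega}dt'\Big)\lesssim1 .
\]
Both functions are linear in $x$, so they are bounded in every $C^l$.

Proposition \ref{exist} thus gives one lifespan $T$ for all data near this trajectory, whatever the starting time. Choose $s_1<s_*$ with $s_*-s_1<T$. By Theorem \ref{thm1}(3), $\zeta_n$ exists on $[0,s_1]$ for large $n$, and converges to $\zeta$ there. By Proposition \ref{exist} and uniqueness, it extends to $[s_1,s_*)$, with $\zeta_n$ and $\pd_s\zeta_n$ bounded in every $C^l$ uniformly in $n$. So $\eta_n$ is global.

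For each $s_2<s_*$, Theorem \ref{thm1}(3) gives convergence on $[0,s_2]$. On $[s_2,s_*)$, both $\zeta_n(s)-\zeta_n(s_2)$ and $\sR^{-\sigma}\pd_s\zeta_n$ tend to zero in $C^l$ as $s_2\to s_*$, uniformly in $n$. The same is true for $\zeta$. With the formula for $v$ in \eqref{resc}, this proves the stated convergence.

Finally, for large $n$, $\zeta_n$ is uniformly $C^1$-close to uniformly invertible linear maps on a ball. So it is an embedding. \qed

\end{document}
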